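\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\pf}{\noindent{\em Proof.}\ }
\newcommand{\qed}{\hfill $\Box$\medskip}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sP}{{\sf P}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title{CM lifts of supersingular K3 surfaces and applications}
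\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every prime $p$ we determine which supersingular K3 surfaces over $\bar\FF_p$ lift to K3 surfaces with complex multiplication. Together with the known case of finite height, this solves the CM lifting problem for K3 surfaces over $\bar\FF_p$. We compute the Artin invariant of every supersingular reduction of a CM K3 surface, and we show that $2p^{17}+O(p^{16})$ supersingular K3 surfaces have a CM lift.
\end{abstract}

\begin{center}
{\large 0. Introduction}
\end{center}

Let $X$ be a K3 surface over $k=\bar\FF_p$. A {\em CM lift} of $X$ is a smooth proper algebraic space over the ring of integers of a finite extension of $W(k)[1/p]$, with special fiber $X$, whose generic fiber has commutative Hodge group. For ordinary $X$, Yu proved that the quasi-canonical lifts are the projective lifts on whose Betti cohomology a power of Frobenius acts, and deduced that they are CM lifts (\cite{Yu}, Theorems 1.12 and 2.5). Ito, Ito and Koshikawa showed that every K3 surface of finite height has a CM lift, and asked about the supersingular case (\cite{IIK}, Theorem 1.1 and Remark 1.3). There Frobenius gives no information, since a power of it is a scalar. Kisin, Lam, Shankar and Srinivasan proved that for $p\geq5$ only finitely many supersingular K3 surfaces have a CM lift (\cite{KLSS}, Theorem 1.2). Their argument does not identify these surfaces.

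In this paper we find all of them, with no restriction on $p$. Let $X$ be supersingular of Artin invariant $\sigma_0$. Let $D$ be the discriminant group of $\NS(X)$ and $\cK\subset D\otimes k$ the characteristic subspace of Ogus. Our main result, Theorem 4.2, says that {\em $X$ has a CM lift if and only if one of the following holds:}
\begin{itemize}
\item[(a)] {\em $\cK$ is defined over $\FF_{p^{2\sigma_0}}$;}
\item[(b)] {\em $\cK$ is defined over $\FF_{p^{2f}}$ for some $1\leq f\leq 11-\sigma_0$;}
\item[(c)] {\em $(D,\cK)$ is one of the explicit pairs $\sP(f,U)$ of \S1.4, where $f\leq10$, the subspace $U\subset\FF_{p^{2f}}$ lies in an $\FF_{p^f}$-line, and $f+2\sigma_0\leq22$ if $p$ is odd.}
\end{itemize}
For $p\geq5$ it follows that exactly one surface of each Artin invariant $8$, $9$, $10$ has a CM lift, and that the total number is $2p^{17}+O(p^{16})$. We also obtain the Artin invariant of an arbitrary supersingular reduction of a CM K3 surface. Ito computed it when the Picard lattice has discriminant prime to $p$ and the order of Hodge endomorphisms is maximal at $p$ (\cite{Ito}, Theorem 1.2).

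The difficulty is that the $p$-adic cohomology of a CM lift can be any self-dual lattice in a given Galois representation. We move such a lattice, one neighbor at a time, to a lattice containing a fixed module over the maximal order. We show that each step changes the reduction by a Frobenius twist. The model for this is the behavior of Gross's quasi-canonical lifts of formal groups \cite{Gr}.

The paper has two parts. Part I is local: \S1 treats characteristic subspaces, and \S2 computes the reductions of CM lattices. In Part II we construct CM lifts (\S3), and then prove the classification and count the surfaces (\S4).

\begin{center}
{\bf Notations}
\end{center}

\noindent
$k=\bar\FF_p$, $W=W(k)$, $K_0=W[1/p]$, and $\sigma$ is the Frobenius\\
$C$, the completion of $\bar K_0$, with a fixed embedding $C\subset\mathbb C$\\
$K$, a finite extension of $K_0$ in $C$\\
$C^\flat$, the tilt of $C$, and $\fm$, the maximal ideal of $\cO_{C^\flat}$\\
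$A=W(\cO_{C^\flat})$ and $\tW=W(C^\flat)$, so that $A[1/p]\cap\tW=A$\\
$H(X)=H^2_{cris}(X/W)$, with $\phi$ the crystalline Frobenius divided by $p$

\medskip
The {\em Hodge line} of a lift over $\cO_K$ is $H^0(\Omega^2)$, viewed in $H(X)\otimes K$ through the isomorphism of \cite{BO}.

Quadratic forms are written $Q$, with $(x,y)=Q(x+y)-Q(x)-Q(y)$. A lattice is {\em self-dual} if $Q$ is integral on it and $(\,,)$ is perfect. A self-dual $\ZZ_p$-lattice of even rank is determined by its rank and determinant. It is {\em split} if it is a sum of hyperbolic planes. Let $H$ be self-dual over $\ZZ_p$, $W$ or $\tW$, and let $\ell\subset H/pH$ be an isotropic line. There is a unique self-dual lattice $H'$ with $H+H'=H+p^{-1}\ell$, because a hyperbolic plane has just two isotropic lines. We call it the {\em neighbor} of $H$ along $\ell$.

\begin{center}
{\large\bf I. Periods and reductions}

\medskip
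{\large 1. Periods}
\end{center}

\hd{1.1.}
Let $D$ be a non-degenerate quadratic space of dimension $2\sigma_0$ over $\FF_p$, and put $\phi=1\otimes\sigma$ on $D\otimes k$. A {\em period} is a pair $(D,\cK)$, where $\cK\subset D\otimes k$ is totally isotropic of dimension $\sigma_0$ and
\[ \dim(\cK\cap\phi\cK)=\sigma_0-1,\qquad \cK\cap D=0 .\]
Its {\em twists} are the periods $(D,\phi^i\cK)$, $i\in\ZZ$.

No non-zero subspace of $\cK$ is $\phi$-stable. So the dimension of $\cK\cap\phi^{-1}\cK\cap\dots\cap\phi^{-i}\cK$ drops by one at each step, and dually for sums. Hence there is a vector $e$, unique up to a scalar, such that $e,\dots,\phi^{\sigma_0-1}e$ is a basis of $\cK$. Moreover $e,\dots,\phi^{2\sigma_0-1}e$ is a basis of $D\otimes k$.

\hd{1.2.}
Let $X$ be supersingular. Then $\NS(X)$ has rank $22$ (\cite{MP}, \cite{KM}, \cite{IIK}) and determinant $-p^{2\sigma_0}$, with $1\leq\sigma_0\leq10$. The lattice $N=\NS(X)\otimes\ZZ_p$ equals $H(X)^{\phi=1}$. We have $pN^\vee\subset N$, and $pQ$ is integral on $N^\vee$ (\cite{O1}; \cite{RS} for $p=2$). The lattice $H(X)$ is self-dual (see \S3.1 for $p=2$), and $\phi H(X)$ is a neighbor of it. The {\em period of $X$} is
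\[ D=(N^\vee/N,\ pQ),\qquad \cK=H(X)/(N\otimes W). \]
We use the same definition for any $F$-crystal with these properties. Up to a twist this is the period of Ogus. For $p\geq5$, isomorphism classes of supersingular K3 surfaces correspond bijectively to those of periods with $\sigma_0\leq10$ \cite{O2}. We need this bijection only for counting surfaces.

The surface $X\otimes_{k,\sigma}k$ has crystal $\phi H(X)$, so its period is $(D,\phi\cK)$. It has a CM lift if and only if $X$ does. Indeed $\sigma$ extends to $\bar K_0$, and complex multiplication is preserved by conjugation, being given by algebraic correspondences (\cite{Bu}; \cite{Hu}, Corollary 0.4).

\hd{Lemma 1.3.}
{\em Let $H$ be a self-dual $F$-crystal of rank $22$ with the same period as $X$. If $H^{\phi=1}\otimes\QQ_p$ has determinant $-1$, then $H\simeq H(X)$ compatibly with $\phi$ and $Q$.}

\medskip\pf
Both $H^{\phi=1}$ and $N$ have the form $N_0(p)\oplus N_1$, where $N_0$ and $N_1$ are self-dual, $N_0/pN_0=D$, and $(p)$ means that $Q$ is multiplied by $p$. The isometry of discriminant groups lifts to the summands $N_0$ by Hensel's lemma. The summands $N_1$ then have the same rank and determinant, so they are isometric. Each crystal is the preimage of $\cK$ in $N^\vee\otimes W$.
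\qed

\hd{1.4.}
The non-vanishing of Moore determinants gives the following fact.
\begin{itemize}
\item[(M)] If $Z\subset\FF_{p^r}$ is an $\FF_p$-subspace of dimension $z$, then $Z\otimes k$ projects isomorphically onto any $z$ cyclically consecutive factors of $\FF_{p^r}\otimes k=k^r$.
\end{itemize}
Let $q=p^f$ and $D_f=\FF_{q^2}$, with the non-split form $Q(x)=\Tr_{\FF_q/\FF_p}(x^{q+1})$. Write $D_f\otimes k=\bigoplus_{i\in\ZZ/2f}\ell_i$, where $c\in\FF_{q^2}$ acts on $\ell_i$ by $c^{p^i}$. Put $\cK_f=\ell_0\oplus\dots\oplus\ell_{f-1}$. For a totally isotropic $\FF_p$-subspace $U\subset D_f$ we define
\[ \sP(f,U)=\bigl(U^\perp/U,\ \text{image of }\cK_f\cap(U^\perp\otimes k)\bigr), \]
the {\em projection} of $(D_f,\cK_f)$ along $U$.

We have $\dim U<f$. By (M), $\cK_f$ meets $(U+\FF_px)\otimes k$ trivially for every $x\in D_f$. Hence $\sP(f,U)$ is a period with $\sigma_0=f-\dim U$. Conditions (a), (b), (c) of the introduction are invariant under twisting and under scaling $Q$ by $\FF_p^\times$.

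\hd{Lemma 1.5.}
{\em A period is isomorphic to some $\sP(f,U)$ if and only if it is defined over $\FF_{p^{2f}}$, that is, $\phi^{2f}\cK=\cK$. Let $m(\sigma_0,f)$ be the sum of $1/|{\rm Aut}|$ over the isomorphism classes of such periods of dimension $2\sigma_0$. Then $m(f,f)=1/(p^f+1)$, and for $1\leq\sigma_0<f$,}
\[ (p^{2(f-\sigma_0)}-1)\,m(\sigma_0,f)=(p^{\sigma_0+1}+1)(p^{\sigma_0}-1)\,m(\sigma_0+1,f). \]

\pf
Clearly $\sP(f,U)$ is defined over $\FF_{p^{2f}}$. Conversely, let $\phi^{2f}\cK=\cK$ and scale $e$ so that $\phi^{2f}e=e$. Then $\sigma_0\leq f$. If $\sigma_0=f$, the map $x\mapsto\sum_i x^{p^i}\phi^ie$ identifies $\FF_{q^2}$ with $D$, and $Q(x)=\Tr(cx^{q+1})$ with $c=(e,\phi^fe)\in\FF_q^\times$. As $c$ is a norm, the period is $\sP(f,0)$. Its automorphism group is $\mu_{q+1}$.

For $\sigma_0<f$ we use the twistor construction of \cite{BL}. Let $D'=D\oplus\langle v,v'\rangle$, where $v,v'$ is a hyperbolic pair. The maximal totally isotropic subspaces of $D'\otimes k$ which do not contain $v$ and project to $\cK$ along $v$ are
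\[ \cK_y=\{x-(x,y)v: x\in\cK\}\oplus k\,(v'+y-Q(y)v),\qquad y\in(D\otimes k)/\cK .\]
The intersection $\cK_y\cap\phi\cK_y$ has codimension one in $\cK_y$ if and only if $\phi y-y$ is orthogonal to $\cK\cap\phi\cK$. In the coordinates $y_i=(y,\phi^ie)$, $0\leq i<\sigma_0$, this says $y_i=y_{i-1}^p$. So there are $p^{2f}$ solutions defined over $\FF_{p^{2f}}$. We have $\cK_y\cap D'\neq0$ exactly for the $p^{2\sigma_0}$ solutions coming from $D$. Thus $(D,\cK)$ is the projection of a period of dimension $2\sigma_0+2$ defined over $\FF_{p^{2f}}$, and the first assertion follows by descending induction.

The isometries of $D'$ that fix $v$ and induce the identity on $D$ form a copy of $D$, which acts on $y$ by translation. The non-split space $D'$ has $(p^{\sigma_0+1}+1)(p^{\sigma_0}-1)$ non-zero isotropic vectors. Counting triples $(D',\cK',v)$ in two ways gives the formula.
\qed

\begin{center}
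{\large 2. Reduction of CM lattices}
\end{center}

\hd{2.1.}
A {\em CM datum} consists of a $22$-dimensional quadratic space $V=V_0\perp V_1$ over $\QQ_p$, a finite extension $E/\QQ_p$ with a non-trivial involution, and an embedding $\tau:E\to C$. We require that $V_0$ be a line over $E$ with $(cx,y)=(x,\bar cy)$. Multipliers such as $t$ and $b$ below act as the identity on $V_1$.

Let $F$ be the fixed field of the involution, $\mathfrak d$ its different over $\QQ_p$, and $\FF_q$ its residue field, $q=p^f$. Let $r$ be the residue degree of $E$, and $\pi$ a uniformizer of $E$, taken in $F$ if $E/F$ is unramified. We can identify $V_0$ with $E$ so that $Q(x)=\Tr_{F/\QQ_p}(ax\bar x)$ and the datum is of one of three types:
\[
\begin{array}{llll}
{\rm(I)} & E/F\text{ unramified}, & a\cO_F=\mathfrak d^{-1}, & \delta:=1;\\
{\rm(II)} & E/F\text{ unramified}, & a\cO_F=\pi\mathfrak d^{-1}, & \delta:=\pi;\\
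{\rm(III)} & E/F\text{ ramified}, & a\cO_F=\mathfrak d^{-1}, & \delta:=\pi-\bar\pi.
\end{array}
\]
Put $L=\cO_E\subset V_0$. Then $Q$ is integral on $L$, its dual in $V_0$ is $L^\vee=\delta^{-1}L$, and $a\delta^{-1}$ generates the inverse different of $E$.

\hd{2.2.}
The rings $\cO_E\otimes A$ and $\cO_E\otimes\tW$ are products of $r$ components. We index them by $m\in\ZZ/r$ so that $\tau$ belongs to $m=0$ and $\sigma^{-1}$ raises $m$ by one. In each component an element has a unique expansion $\sum_{j\geq0}[x_j]\pi^j$ with $x_j\in C^\flat$.

For $\rho=|v|<1$, $v\in C^\flat$, let $A(\rho)$ be the subring defined by $|x_j|\leq\rho^{-j}$ for all $j$. Its units are the elements with $|x_0|=1$. It has a reduction homomorphism to $k[[T]]$, which sends $[x]\pi^j$ to $(xv^j\bmod\fm)T^j$.

Let $u=\tau(\pi)^\flat$, $u_m=u^{1/p^m}$ and $\rho_m=|u_m|$. Let $\eta\in\cO_E\otimes A$ be $[u]-\pi$ in component $0$ and $1$ elsewhere. It generates the kernel of $\tau\otimes\theta$, where $\theta:A\to\cO_C$ is Fontaine's map. Consider the equation $s=\eta\,\sigma^{-1}(s)$, which defines the Weierstrass product of \cite{FF}. It says that $s_m=\sigma^{-m}(s_0)$ for $0\leq m<r$ and $s_0=([u]-\pi)\sigma^{-r}(s_0)$. Solving for one coefficient at a time, we find a solution in $\cO_E\otimes A$ whose constant terms $c_m$ satisfy $|c_m|=\rho_m^{p^r/(p^r-1)}$.

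The coefficients $x_j$ of $s_0/[c_0]$ satisfy $|x_j|\leq\rho_0^{-j}$. Indeed, this bound for the earlier coefficients gives it for $x_j-x_j^{1/p^r}$, hence for $x_j$. Therefore
\[ s_m=[c_m]\,(1-\pi/[u_m])\,s'_m,\qquad s'_m\in1+(\pi/[u_{m+r}])A(\rho_{m+r}). \tag{2.2.1} \]
In particular $\sigma^{-1}(s)$ does not vanish under $\tau'\otimes\theta$ for any embedding $\tau'$, since $|\tau'(\pi)|=\rho_0<\rho_1$. So $s$ and $\eta$ generate the same ideal of $E\otimes B_{dR}^+$.

Put $t=\bar s/s\in(\cO_E\otimes\tW)^\times$. It is an isometry of $V\otimes\tW$. Put $t^\natural=t$ in types (I) and (II), and $t^\natural=(t-1)/\delta$ in type (III). We claim that for $0\leq m<f$,
\[ t^\natural_m=\frac{[\gamma_m]\,g_m}{1-\pi/[u_m]},\qquad g_m\in A(\rho_{m+f})^\times, \tag{2.2.2} \]
where $|\gamma_m|=\rho_m^{-q/(q+1)}$ in types (I) and (II), and $|\gamma_m|=\rho_m^{-1}$ in type (III).

In types (I) and (II) we have $r=2f$ and $t_m=s_{m+f}/s_m$, so this follows from (2.2.1). In these types also
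\[ t_{m+f}=1/t_m\in A(\rho_{m+f}),\ \text{with constant term in }\fm, \tag{2.2.3} \]
because $|\gamma_mu_m|^{-1}=\rho_m^{-1/(q+1)}<\rho_{m+f}^{-1}$. In type (III) we have $r=f$. Since $\delta$ divides $\bar\pi^j-\pi^j$, we have $\bar s'_m/s'_m=1+\delta[u_{m+f}]^{-1}y$ with $y\in A(\rho_{m+f})$. Then
\[ t_m^\natural=([u_m]-\pi)^{-1}\bigl(1+([u_m]-\bar\pi)[u_{m+f}]^{-1}y\bigr), \]
which proves the claim.

\hd{2.3.}
By Fargues's theorem, finite free Breuil--Kisin--Fargues modules over $A$ are equivalent to pairs $(\Lambda,\Xi)$, with $\Lambda$ a $\ZZ_p$-lattice and $\Xi$ a $B_{dR}^+$-lattice in $\Lambda\otimes B_{dR}$ (\cite{BMS}, Theorem 4.28). Let $\Xi=t(V\otimes B^+_{dR})$. For a lattice $\Lambda\subset V$, the module attached to $(\Lambda,\Xi)$ is
\[ M(\Lambda)=\{h\in V\otimes_{\ZZ_p}A:\ th\in\Lambda\otimes\tW\},\qquad \phi=\sigma(\bar\eta/\eta)\,\sigma. \]
This is immediate when $\Lambda$ is the sum of $L$ and a lattice in $V_1$. It follows in general because all lattices are commensurable. Put
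\[ H(\Lambda)=M(\Lambda)\otimes_AW\subset V\otimes K_0 .\]
Here $\phi=b\sigma$, where $b$ is the image of $\sigma(\bar\eta/\eta)$ and has determinant $1$. If $\Lambda$ is self-dual, so are $M(\Lambda)$ and $H(\Lambda)$.

\hd{Lemma 2.4.}
{\em Let $\fX$ be a CM lift of a supersingular K3 surface $X$, and let $\Lambda=H^2_{et}(\fX_C,\ZZ_p(1))$. Then $V=\Lambda\otimes\QQ_p$ carries a CM datum in which $E$ is a completion of the CM field of $\fX_C$. We have $[E:\QQ_p]\leq20$, and $H(X)\simeq H(\Lambda)$ up to scaling $Q$ by $\ZZ_p^\times$.}

\medskip\pf
The transcendental part of the Betti cohomology is a line over a CM field ${\sf E}$ of degree at most $20$ \cite{Za}. This field acts by algebraic correspondences (\cite{Bu}, \cite{Hu}). After enlarging $K$, the crystalline representation $V$ is thus the sum of its algebraic part and of one summand for each place of ${\sf E}$ above $p$.

All slopes of $\phi$ are zero, so the Hodge--Tate weights of each summand add up to zero. Hence the weights $1$ and $-1$ occur in the same summand $V_0$. They belong to conjugate embeddings of ${\sf E}$, so the corresponding place is stable under conjugation. Let $E$ be the completion at this place, and let $\bar\tau$ be its character on the Hodge line.

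The lattice $D_{dR}(V)\otimes B_{dR}^+$ is $E$-stable. It is therefore determined by the Hodge filtration, and it equals $\Xi$. By \cite{BMS}, Theorems 14.3 and 14.5, the twisted $A_{\rm inf}$-cohomology of $\fX$ in degree $2$ is $M(\Lambda)$, and its specialization to $W$ is $H(X)$. These comparisons respect cup products. The identification of $H^4$ is determined up to $\ZZ_p^\times$.
\qed

\hd{Lemma 2.5.}
{\em Let $\Lambda$ be self-dual, with $\pi^nL\subset\Lambda$ for some $n\geq1$. For $l\in\pi^{n-1}L$ and $h\in M(\Lambda)$, the image of $(th,pl)\in\tW$ in $C^\flat$ lies in $\fm$.}

\medskip\pf
The projection of $\Lambda$ to $V_0$ lies in $\pi^{-n}L^\vee$. Write the $V_0$-component of a vector $x$ as $\pi^{-n}\delta^{-1}x'$. Then $h'\in\cO_E\otimes A$, as $t$ is a unit. Let $Z\subset\FF_{p^r}$ be the image of $\Lambda$ under $x\mapsto x'\bmod\pi$. The constant terms of $th'$ form an element $y=(y_m)$ of $Z\otimes C^\flat$. The image of $(th,pl)$ in $C^\flat$ is an $\FF_p$-rational linear form in $y$. So it suffices to prove that $y\in Z\otimes\fm$.

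Suppose not. By (M), there is an index $0\leq m_0<\dim Z$ with $|y_{m_0}|\geq1$. By (2.2.3), $m_0<f$. By (M) and Nakayama's lemma, the map
\[ \Lambda\otimes A\ \to\ \bigoplus_{0\leq m\leq m_0}(\cO_E\otimes A)_m/([u_m]-\pi),\qquad x\mapsto\overline{x'} \]
is surjective. Choose $x$ mapping to $(0,\dots,0,1)$, and put $z=t^\natural h'\,\overline{x'}$.

We have $(th,x)\in\tW$. The contribution of $V_1$ to this pairing lies in $A[1/p]$, and so does $(h,x)$. It follows that
\[ \lambda(z):=\Tr(a'z)\in A[1/p]+\tW, \tag{2.5.1} \]
where $a'\in E$ generates $\pi^{-\nu-1}$ times the inverse different. Here $\nu=2n$ in type (II) and $\nu=2n-1$ otherwise. In all cases $\nu\geq1$.

We estimate the coefficients $z_{m,j}$ of $z$ for $j\leq\nu$. Put $\rho=\rho_{m_0}$, and let $c$ be the constant term of $[\gamma_{m_0}]h'_{m_0}$. Then $|c|=|y_{m_0}|\geq1$ in types (I) and (II), and $|c|=\rho^{-1}$ in type (III). In all types $|\gamma_{m_0}/c|<\rho^{-1}$.

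\smallskip
i) By (2.2.2), $z_{m_0}/[c]$ lies in $A(\rho)$ and reduces to a non-zero constant times $1/(1-T)$. So $|z_{m_0,j}|=|c|\rho^{-j}$.

ii) For $m<m_0$, the choice of $x$ cancels the denominator in (2.2.2), so $z_m\in A(\rho_f)$. For $m\geq f$ the same holds by (2.2.3). In these cases $|z_{m,j}|\leq\rho_f^{-\nu}<\rho^{-\nu}$.

iii) For $m_0<m<f$ we have
\[ |z_{m,j}|\leq|\gamma_m|\rho_m^{-\nu}\leq\rho_m^{-\nu-1}\leq\rho^{-(\nu+1)/p}\leq\rho^{-\nu}. \]
The second inequality is strict in types (I) and (II), and $|c|>1$ in type (III).

\smallskip
Thus $v=z_{m_0,\nu}$ has absolute value greater than $1$ and greater than that of every other $z_{m,j}$ with $j\leq\nu$. Let $\tilde z$ be the truncation of $z$ after $\pi^\nu$, so that $\lambda(\tilde z)\equiv\lambda(z)$ modulo $\tW$. Then $\tilde z/[v]\in\cO_E\otimes A$. Its image in $\cO_E\otimes W$ is $\pi^\nu$ in component $m_0$ and $0$ elsewhere, and $\lambda$ of this image does not lie in $W$. On the other hand, (2.5.1) and $A[1/p]\cap\tW=A$ give $\lambda(\tilde z/[v])\in[v^{-1}]A[1/p]+A$. The image of this set in $K_0$ is $W$, a contradiction.
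\qed

\hd{Lemma 2.6.}
{\em In Lemma 2.5, suppose that $l\notin\Lambda$ and $\phi H(\Lambda)\neq H(\Lambda)$. Let $\Lambda^+=\ZZ_pl+\{x\in\Lambda:(x,l)\in\ZZ_p\}$ be the neighbor of $\Lambda$ along $pl$. Then $H(\Lambda^+)=\phi H(\Lambda)$.}

\medskip\pf
Put $M=M(\Lambda)$ and $H=H(\Lambda)$. By Lemma 2.5 and self-duality, $t^{-1}pl=\alpha e$ in $M\otimes C^\flat$, with $e\in M/pM$ primitive and $0\neq\alpha\in\fm$. Then $Q(e)=0$ and $\phi(e)=\alpha^{1-p}e$. Let $\bar e\in H/pH$ be the image of $e$.

Lift $e$ to a member of a hyperbolic pair $\tilde e,\tilde e^*$ in $M$. Replacing this pair by $p^{-1}\tilde e,\,p\tilde e^*$ gives a free module $M^+$ with $M^+[1/p]=M[1/p]$. By uniqueness of neighbors, $tM^+\otimes\tW=\Lambda^+\otimes\tW$. Hence $M^+=M(\Lambda^+)$, and $H(\Lambda^+)$ is the neighbor of $H$ along $\bar e$.

Let $\Delta\in A$ be the determinant of $\sigma(\eta)$ on $\cO_E\otimes A$. It is a unit in $\tW$, and its image in $W$ is $p$ times a unit. Both $\Delta\sigma(\eta)^{-1}$ and $\Delta\wedge^2\sigma(\eta)^{-1}$ are integral, by the formula for the minors of an inverse matrix. So $\Delta\phi$ preserves $M$, and $\Delta\wedge^2\phi$ preserves $\wedge^2M$; this can be checked over $A[1/p]$ and over $\tW$. For $x\in M/pM$ we obtain
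\[ \Delta\phi(x)\wedge e\ \in\ \alpha^{p-1}\wedge^2(M/pM). \]
So the image of $p\phi$ on $H/pH$ is contained in $k\bar e$. It is non-zero since $\phi H\neq H$. Thus $\phi H$ is also the neighbor of $H$ along $\bar e$.
\qed

\hd{Lemma 2.7.}
{\em Let $\Lambda\supset L$ be self-dual. Put $B=\pi^{-1}L/L$ and $U=(\Lambda\cap\pi^{-1}L)/L\subset B$. Up to a twist, the period of $H(\Lambda)$ is as follows.

In type {\rm(I)}, $U=0$ and the period is $\sP(f,0)$.

In type {\rm(II)}, identify $(B,-pQ)$ with $D_f$ linearly over $\FF_{q^2}$. The period is $\sP(f,U)$, and $f+\sigma_0\leq11$.

In type {\rm(III)}, write $(B,-pQ)=(\FF_q,\Tr\beta x^2)$ and $\beta=z^{q+1}$ with $z\in\FF_{q^2}$. The period is $\sP(f,zU)$, and $f+2\sigma_0\leq22$ if $p$ is odd.

In all types $H(\Lambda)^{\phi=1}\cap V_1=\Lambda\cap V_1$.}

\medskip\pf
Put $\Lambda_i=\Lambda\cap V_i$. The discriminant forms of $\Lambda_0$ and $\Lambda_1$ are opposite, so $\Lambda_0^\vee/\Lambda_0$ is generated by $\dim V_1\leq22-2f$ elements.

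In types (I) and (II), $b$ is $-\pi$ in component $f-1$, it is $-\pi^{-1}$ in component $2f-1$, and it is $1$ elsewhere. Let $\cL\subset V_0\otimes K_0$ be the lattice obtained from $L\otimes W$ by multiplying the components $f,\dots,2f-1$ by $\pi^{-1}$. Then $\phi\cL=\cL$.

\smallskip
(I) Here $\Lambda=L\oplus\Lambda_1$ and $H(\Lambda)=\Lambda\otimes W$. The lattice $\pi\cL$ is $\phi$-stable with dual $\cL$. The image of $L\otimes W$ in $\cL/\pi\cL$ is a sum of $f$ consecutive eigenlines of $\FF_{q^2}$. So the period is a twist of $\sP(f,0)$.

\smallskip
(II) Here $B=L^\vee/L$, and $\Lambda_1^\vee/\Lambda_1$ is $U^\perp/U$ with the form $-pQ$. The quotient $\Lambda/(L\oplus\Lambda_1)$ consists of the pairs $(x,[x])$ with $x\in U^\perp$. Write $B\otimes k=\cK^+\oplus\cK^-$, with components $m<f$ and $m\geq f$ respectively. By (2.2.2) and (2.2.3), the eigenvalues of $t$ have absolute value $>1$ on $\cK^+$ and $<1$ on $\cK^-$. We exhibit elements of $M(\Lambda)$ modulo $(L\oplus\Lambda_1)\otimes A$.

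If $x\in\cK^+\cap(U^\perp\otimes k)$, then $(t^{-1}x,[x])$ is such an element, and it reduces to $(0,[x])$. If $y\in\cK^-$, then by (M) there is $x\in U^\perp\otimes\fm$ with $\cK^-$-component $ty$, and $(t^{-1}x,[x])$ reduces to $(y,0)$. These reductions span a space of dimension $2f-\dim U$, which is the length of $H(\Lambda)/((L\oplus\Lambda_1)\otimes W)$. Hence $H(\Lambda)=\cL\oplus H_1$, where $H_1/(\Lambda_1\otimes W)$ is the projection of $\cK^+$ along $U$. This gives the period. The inequality follows from $\dim U^\perp/U=2\sigma_0\leq22-2f$.

\smallskip
(III) Since $t\equiv1$ modulo $\delta$, it preserves $\Lambda\otimes\tW$. So $H(\Lambda)=\Lambda\otimes W$. The element $b$ is $\bar\pi/\pi$ in component $f-1$ and $1$ elsewhere. Let $v$ span this component of $B\otimes k$. Then $pQ(v)\neq0$ in $k$. For $y\in L^\vee\otimes W$ we have $(b-1)y\equiv\kappa\,p(y,v)v$ modulo $L\otimes W$, for a constant $\kappa\in k^\times$. As $b$ is an isometry, $\kappa=-1/pQ(v)$.

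Let $\Gamma$ be the dual of $\Lambda+\pi^{-1}L$. Then $\Gamma\otimes W$ is $\phi$-stable. On $(\Gamma^\vee/\Gamma)\otimes k$ we have $\phi=r_v\sigma$, where $r_v$ is the reflection in $v$.

Write $Q_B=pQ|_B$ and $(\,,)_B$ for its bilinear form. Give $\DD=B^*\oplus B$ the form $(\lambda,x)\mapsto\lambda(x)+Q_B(x)$. Then $B^\perp=\{(-(x,\cdot)_B,x)\}$ is isometric to $(B,-Q_B)$. Let $U'\subset B^\perp$ correspond to $U$. The pairing identifies $\Lambda/\Gamma$ with the annihilator of $U$ in $B^*$. So $(\Lambda/\Gamma)\oplus B=U'^\perp$, and the sum map identifies $U'^\perp/U'$ isometrically with $\Gamma^\vee/\Gamma$. Thus $H(\Lambda)/(\Gamma\otimes W)$ is the projection of $B^*\otimes k$ along $U'$.

Now $\DD$ is a quadratic plane over $\FF_q$. The operator $\phi=r_v\sigma$ on $\DD\otimes k$ is $\FF_q$-linear and fixes $B^\perp$ pointwise. It permutes the $f$ component planes cyclically, and $\phi^f$ exchanges the two isotropic lines in each of them. So the fixed space of $\phi$ is the anisotropic plane $D_f$, and $B^*\otimes k$ is a twist of $\cK_f$. After multiplying by an element of norm one, $B^\perp$ becomes $z\FF_q$ and $U'$ becomes $zU$. For odd $p$ we have $B=L^\vee/L$, so $\Lambda_0^\vee/\Lambda_0$ has dimension $f-2\dim U=2\sigma_0-f$. This gives the inequality.

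\smallskip
In each case the subspace we found contains no rational vector, by \S1.4. So the $\phi$-stable lattice we used is spanned by all of $H(\Lambda)^{\phi=1}$. The last assertion is clear from the descriptions of $H(\Lambda)$.
\qed

\hd{Theorem 2.8.}
{\em Let $X$ be a supersingular K3 surface with a CM lift, and let $E$ and $\Lambda$ be as in Lemma 2.4. Put $U=0$ in type {\rm(I)}, and
\[ U=\bigl((\Lambda\cap\pi^{-1}L)+L\bigr)/L \]
in types {\rm(II)} and {\rm(III)}. Then $X$ has Artin invariant $f-\dim U$. Up to a twist and a scaling of $Q$, its period is the one given for $U$ in Lemma 2.7, and the inequalities there hold.}

\medskip\pf
If $L\not\subset\Lambda$, take $n$ minimal with $\pi^nL\subset\Lambda$, and $l\in\pi^{n-1}L$ outside $\Lambda$. By Lemma 2.6, replacing $\Lambda$ by $\Lambda^+$ twists the period. It lowers the length of $L/(L\cap\Lambda)$ by one. It does not change $U$, since $(\pi^{-1}L,L)\subset\ZZ_p$ in types (II) and (III). After finitely many steps Lemma 2.7 applies.
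\qed

\hd{Remark 2.9.}
The hypotheses of \cite{Ito}, Theorem 1.2 force type (I), and we recover Ito's formula $\sigma_0=f$. His proof also uses Lubin--Tate characters and integral $p$-adic Hodge theory.

\begin{center}
{\large\bf II. Applications}

\medskip
{\large 3. Construction of CM lifts}
\end{center}

\hd{3.1.}
Let $X$ be supersingular and $H=H(X)$. Let $R=W[[x_1,\dots,x_{20}]]$ be its deformation ring, and $H_R$ the second de Rham cohomology of the universal formal family. The Kodaira--Spencer map is an isomorphism, and the connection $\nabla$ is topologically quasi-nilpotent \cite{De}.

The cup product on $H_R$ is even, also for $p=2$. To see this, note that $2$-adic cohomology is a local system on the connected generic fiber of ${\rm Spf}\,R$ (\cite{SW}, Theorem 10.5.1), which has algebraizable points \cite{De}. So it is even for every formal lift. By \cite{BMS} and $A\cap2\tW=2A$, the $A_{\rm inf}$-cohomology of every lift is even, and hence so is its de Rham cohomology. Finally, an element of $R$ that is divisible by $2$ at all $\cO_K$-points, for all $K$, is divisible by $2$.

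\hd{Lemma 3.2.}
{\em Let $\fX$ be a formal lift of $X$ over $\cO_K$. Every isotropic line in $H^2_{dR}(\fX/\cO_K)$ that is congruent modulo $p$ to the Hodge line is the Hodge line of a formal lift congruent to $\fX$ modulo $p$.}

\medskip\pf
Let $\fX$ correspond to the point $x$. Let $e$ generate the Hodge line over $R$, and complete it to a hyperbolic pair $e,e^*$. The lines in question are spanned by $e+py-p^2Q(y)e^*$, with $y\in\langle e,e^*\rangle^\perp\simeq\cO_K^{20}$. The Hodge line at $x+pz$ is spanned by
\[ \sum_\alpha\nabla^\alpha(e)(x)\,\frac{(pz)^\alpha}{\alpha!}. \]
So $y$ is a restricted power series in $z$. For $|\alpha|\geq2$, the number $p^{|\alpha|-1}/\alpha!$ is divisible by $p$, unless $p=2$ and $z^\alpha=z_i^{2^j}$. Hence $z\mapsto y$ reduces to an additive polynomial map $k^{20}\to k^{20}$ whose linear part is the Kodaira--Spencer isomorphism. Such a map is \'etale and surjective. We conclude by Hensel's lemma.
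\qed

\hd{Lemma 3.3.}
{\em Let $\Lambda$ be a self-dual lattice in a CM datum, and let $H(\Lambda)\simeq H$ be an isometry of $F$-crystals. Then $X$ has a formal lift $\fX$ over some $\cO_K$ whose Hodge line is an eigenline of $E$ in $V_0\otimes K$, and to which every $\xi\in\NS(X)$ with $c_1(\xi)\in\Lambda\cap V_1$ lifts.}

\medskip\pf
We use successive approximation in the manner of \cite{Fa}, \S7 and \cite{K2}, \S1.5.

Let the Galois group of $K$ act trivially on $V_1$. Let it act on $V_0$ by the quotient of the Lubin--Tate character of $(E,\tau)$ and its conjugate, in the order that gives $D_{dR}(V)\otimes B_{dR}^+=\Xi$. Take $K$ so large that $\Lambda$ is stable. The representation is crystalline, and the line ${\rm Fil}^1D_{dR}(V)$ is an eigenline of $E$. We shall realize it as a Hodge line.

Let $\varpi$ be a uniformizer of $K$, with Eisenstein polynomial $\cE(w)$ of degree $d$. Put $\fS=W[[w]]$, with $\sigma(w)=w^p$. Let $\fM$ be the Breuil--Kisin module of $\Lambda$ \cite{K1}. Its base change to $A$ is $M(\Lambda)$ (\cite{BMS}, Proposition 4.34). So $\fM$ is self-dual and $\sigma^*\fM/w=H$.

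\smallskip
{\em Step 1: a normal form.}
Let $\fM'\subset\fM[1/\cE]$ be the image of $\sigma^*\fM$ under $\phi$. The Hodge--Tate weights of $V$ and $\wedge^2V$ lie in $[-1,1]$, so $\cE\fM'\subset\fM$ and $\cE\wedge^2\fM'\subset\wedge^2\fM$. Isotropic vectors span $\fM'$, and $\phi H\neq H$. So there is an isotropic $v'\in\fM'$ with $\cE v'$ primitive in $\fM$. Choose an isotropic $v\in\fM$ with $(v,\cE v')=1$. By duality $\cE v\in\fM'$. If $y\in\fM'$ is orthogonal to $v$ and $v'$, then $\cE v'\wedge y\in\wedge^2\fM$, so $y\in\fM$. Hence $v$ and $v'$ have the same orthogonal complement in $\fM$ and in $\fM'$.

It follows that $\sigma^*\fM$ has a hyperbolic basis $e,e_1,\dots,e_{20},e^*$ in which its Frobenius is $g_0\,\mu(\sigma\cE)\,\sigma$. Here $g_0$ is an orthogonal matrix over $\fS$, and $\mu(z)={\rm diag}(z,1,\dots,1,z^{-1})$. We use this basis to identify $\sigma^*\fM$ with $H\otimes\fS$. Write $\phi_0$ for $\phi\otimes\sigma$ on $H\otimes\fS$, and $\Ad(h)=\phi_0h\phi_0^{-1}$.

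Let $\cT$ be the ring of power series over $K_0$ converging for $|w|\leq|\varpi|$, with the supremum norm. Put
\[ S=W[w]+\{y\in\cT:\|y\|\leq|p|\},\qquad I=S\cap w^d\cT .\]
Then $\fS\subset S$, elements of $I$ have norm at most $|p|$, and $\sigma(I)\subset pI$. The root groups of $\SO$ have weights $0,\pm1$ under $\mu$. Decomposing $\sigma(h)$ in the big cell, we see that
\[ h\in\SO(S),\ h\equiv1\bmod I\quad\Longrightarrow\quad\Ad(h)\in\SO(S),\ \Ad(h)\equiv1\bmod I. \tag{3.3.1} \]

Call $Y\in\SO(\cT)$ {\em admissible} if $Y(0)=1$ and $G_Y:=Y\Ad(Y)^{-1}$ lies in $\SO(S)$. The Frobenius of $\sigma^*\fM$ is $G\phi_0$ with $G\in\SO(S)$, because $\sigma\cE/p\in S^\times$. The unique Frobenius-equivariant section $H\to\sigma^*\fM\otimes\cT$ is therefore an admissible matrix $Y$, with $G_Y=G$. The line ${\rm Fil}^1D_{dR}(V)$ is spanned by $Y(\varpi)^{-1}e$ (\cite{K1}, \S1.2).

\smallskip
{\em Step 2: the universal family.}
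Since $\phi(e)\in pH$, the vector $e$ spans the Hodge line modulo $p$, by Mazur's theorem. By Lemma 3.2 some lift over $W$ has Hodge line $We$. Take it as the origin of ${\rm Spf}\,R$. Identify $H_R$ isometrically with $H\otimes R$, by the identity at the origin, so that the Hodge line is $Re$. Let $Y_R$ be the matrix of horizontal sections with $Y_R(0)=1$. It converges on the open unit polydisc, and the Hodge line at a point $x$ is spanned by $Y_R(x)^{-1}e$.

For $x\in(w\fS)^{20}$ put $Y_x=Y_R(x(w))$. The Frobenius of the family pulled back to $\fS$ is horizontal, so it equals $\phi_x=G_{Y_x}\phi_0$. The vectors $\phi_x(e)$, $\phi_x(e_i)$ and $p\phi_x(e^*)$ are integral, as the crystalline Frobenius kills the first step of the Hodge filtration modulo $p$. The orthogonal complement of the $\phi_x(e_i)$ is a hyperbolic plane over $\fS$. In it, $\phi_x(e)$ and $p\phi_x(e^*)$ are isotropic with pairing $p$, and the second is primitive because it is so at $w=0$. So $\phi_x(e)$ is divisible by $p$. Thus $G_{Y_x}\in\SO(\fS)$, and $Y_x$ is admissible.

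\smallskip
{\em Step 3: approximation.}
Let $P\subset\SO$ be the stabilizer of the line spanned by $e$. For $g\in P(\fS)$ with $g(0)=1$, the matrix $\Ad(g)$ is integral. So we may replace $Y$ by $gY$ without changing its admissibility or the line spanned by $Y(\varpi)^{-1}e$.

Suppose that $YY_x^{-1}\equiv1+Zw^n$ modulo $w^{n+1}$, with $1\leq n<d$. Then $G_YG_{Y_x}^{-1}$ satisfies the same congruence. Elements of $S$ have coefficients in $W$ in degrees less than $d$, so $Z\in{\rm Lie}\,\SO(H)$. By the Kodaira--Spencer isomorphism, $Z$ is the sum of an element of ${\rm Lie}\,P$ and of $dY_R(0)(c)$, for some $c\in W^{20}$. Replacing $x$ by $x+cw^n$ and $Y$ by a suitable $gY$ removes $Z$. Starting from $x=0$, we arrive at $Y\equiv Y_x$ modulo $w^d$.

Put $h=YY_x^{-1}$, so that $h=G_Y\Ad(h)G_{Y_x}^{-1}$. Define $h_0=1$ and $h_{n+1}=G_Y\Ad(h_n)G_{Y_x}^{-1}$. Then $h_n\equiv h$ modulo $w^{p^n}$, and $h_n\equiv1$ modulo $I$ by (3.3.1). Hence $h(\varpi)\equiv1$ modulo $p$. In the de Rham cohomology of the lift at $x(\varpi)$, the desired line is spanned by $h(\varpi)^{-1}e$. Lemma 3.2 now gives $\fX$.

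\smallskip
{\em Step 4: line bundles.}
We write $\xi$ also for its Chern class. If $\xi\in\Lambda\cap V_1$, it gives a $\phi$-invariant element of $\fM$. So $Y\xi\in H\otimes\fS$ and $(Y\xi,e)\in\cE\fS$. These properties survive the replacement of $Y$ by $gY$. Therefore the coefficients of $(Y_x\xi,e)$ in degrees less than $d$ lie in $pW$.

A line bundle lifts along a nilpotent divided power thickening if and only if its crystalline Chern class has zero image in $H^2(\cO)$ (\cite{O1}, \S1). Suppose that $\xi$ lifts to $k[w]/w^n$, with $n<d$. Its Chern class over the divided power envelope of $(p,w^n)\subset\fS$ is horizontal, so it equals $Y_x\xi$. Give $(w^n)\subset k[w]/w^{n+1}$ the trivial divided powers. The obstruction to the next lift is then $(Y_x\xi,e)$ modulo $(p,w^{n+1})$, which is zero. So $\xi$ lifts to $k[w]/w^d=\cO_K/p$.

The remaining obstruction lies in $H^2(\fX,1+p\cO)$. Its logarithm is $p$-adically the image of the Chern class in $H^2(\fX,\cO)$, up to sign (\cite{BO}, \S3), and this vanishes because $\xi$ is orthogonal to the Hodge line. For odd $p$ the logarithm is injective. For $p=2$ it is an isomorphism $1+4\cO\to4\cO$, and it induces $y\mapsto y+y^2$ on $(1+2\cO)/(1+4\cO)=\cO/2$. This map is injective on $H^2(\fX,\cO/2)$, since Frobenius is zero on $H^2(X,\cO_X)$. So the obstruction vanishes in all cases.
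\qed

\hd{3.4.}
We use the Kuga--Satake construction in the following form (\cite{MP}, \S5 for odd $p$; \cite{KM}, Appendix A and \cite{IIK}, \S\S4--5 in general). Let $\xi$ be a primitive ample class with $c_1(\xi)\neq0$ in $H^1(X,\Omega^1)$, so that the deformation ring $R_\xi$ of $(X,\xi)$ is formally smooth over $W$. There is an abelian scheme $\mathfrak A$ over $R_\xi$. Over $R_\xi[1/p]$ there are embeddings $\iota$ of the primitive cohomology into $\End H^1(\mathfrak A)$, as $\ell$-adic sheaves and as bundles with connection. At each point of characteristic zero they come from a morphism of rational Hodge structures. We have $\iota(y)^2=Q(y)$ up to a fixed sign, and ${\rm Fil}^1H^1_{dR}$ is the kernel of $\iota(\omega)$, where $\omega$ spans the Hodge line.

\hd{Proposition 3.5.}
{\em Let $\Lambda\supset L$ be a self-dual lattice in a CM datum with $[E:\QQ_p]\leq20$, of type {\rm(I)} if $\sigma_0=1$. If $H(\Lambda)\simeq H(X)$, then $X$ has a projective CM lift.}

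\medskip\pf
The space ${\sf T}_p=(V_0\otimes K_0)^{\phi=1}$ is a non-degenerate subspace of $N\otimes\QQ_p$ and a line over $E$. We may change the given isomorphism by any isometry of $N$ acting trivially on $N^\vee/N$. These isometries form an open subgroup of ${\rm O}(N\otimes\QQ_p)$.

By weak approximation, choose a subspace ${\sf T}\subset\NS(X)_\QQ$ that is $p$-adically close to ${\sf T}_p$ and, over $\mathbb R$, close to a subspace orthogonal to an ample class. Then ${\sf T}$ is negative definite, and ${\sf T}^\perp$ contains a primitive ample class $\xi$. Orbits of non-degenerate subspaces are open, so we may assume that ${\sf T}\otimes\QQ_p={\sf T}_p$.

Choose a generator $\alpha_0$ of $E$ with $\bar\alpha_0=-\alpha_0$. It is a regular semisimple element of $\mathfrak{so}({\sf T}_p)$. So an element $\alpha\in\mathfrak{so}({\sf T})$ close to $\alpha_0$ is conjugate, by an isometry close to $1$, to a generator of $E$. We may thus assume that ${\sf E}=\QQ[\alpha]$ satisfies ${\sf E}\otimes\QQ_p=E$. Then ${\sf E}$ is a field, and it is a CM field because ${\sf T}$ is definite.

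Take $\fX$ as in Lemma 3.3. By Lemma 2.7, $c_1(\xi)\in\Lambda\cap V_1$. So $\xi$ lifts and $\fX$ is projective.

We check that $c_1(\xi)\neq0$ in $H^1(X,\Omega^1)$. Otherwise $\xi=e+py$ with $y\in H$ and $e$ primitive, $\phi(e)\in pH$. Then $\xi=\phi(\xi)\equiv p\phi(y)$ modulo $p$. So $\phi H$ and $\phi^{-1}H$ are both the neighbor of $H$ along $\xi$, and $\sigma_0=1$. But in type (I) the Hodge line modulo $p$ lies in the summand $L\otimes k$, while $\xi$ lies in the other summand. Thus \S3.4 applies. The rest of the argument follows \cite{Ny} and \cite{IIK}.

We claim that each $\zeta\in\NS(X)_\QQ$ orthogonal to $\xi$ defines an element of $\End(\mathfrak A_k)_\QQ$ with $\ell$-adic and crystalline realizations $\iota(\zeta)$. The image of $N\otimes k$ in $H/pH$ has dimension $22-\sigma_0\geq12$. So $\NS(X)$ is generated by classes $\zeta_0$ that are independent of $\xi$ in $H^1(X,\Omega^1)$. For such a class, $(X,\xi,\zeta_0)$ lifts to $W$. On this lift the projection of $\zeta_0$ to $\xi^\perp$ is a Hodge class. Its image under $\iota$ is a rational endomorphism of the abelian variety, which we specialize. The realizations of $\iota$ on the special fiber do not depend on the lift, because $\iota$ is a map of local systems and is horizontal. This proves the claim.

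Choose $\gamma\in{\sf E}$ with $\gamma\bar\gamma=1$ and ${\sf E}=\QQ(\gamma)$, and extend it by the identity on ${\sf T}^\perp$. On $\xi^\perp$ it is a product of an even number of reflections, in vectors $\zeta_i\in\NS(X)_\QQ$. Then $g=\prod\iota(\zeta_i)\in\End(\mathfrak A_k)_\QQ$ satisfies $g\,\iota(y)\,g^{-1}=\iota(\gamma y)$. As $\gamma$ preserves the Hodge line of $\fX$, the element $g$ preserves ${\rm Fil}^1H^1_{dR}$. By \cite{BO}, Theorem 3.15, it lifts to a rational endomorphism of the Kuga--Satake variety of $\fX$.

Conjugation by $g$ preserves the primitive Betti cohomology of $\fX_{\mathbb C}$, as one checks $\ell$-adically. It induces a Hodge isometry with the same characteristic polynomial as $\gamma$, acting non-trivially on $H^{2,0}$. So the transcendental part lies in a Hodge substructure that is a line over ${\sf E}$. Its Hodge group commutes with ${\sf E}$ and is therefore commutative.
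\qed

\begin{center}
{\large 4. Classification}
\end{center}

\hd{Lemma 4.1.}
{\em Every period with $\sigma_0\leq10$ that satisfies {\rm(a)}, {\rm(b)} or {\rm(c)} is a twist of the period of $H(\Lambda)$, for a split self-dual lattice $\Lambda\supset L$ in a CM datum with $[E:\QQ_p]\leq20$. In case {\rm(a)} the datum can be taken of type {\rm(I)}.}

\medskip\pf
By Lemma 1.5 the period is some $\sP(f,U)$ with $f\leq10$. We take $F$ unramified of degree $f$. We glue a lattice $\Lambda_0\supset L$ in $V_0$ to a lattice $\Lambda_1$ of rank $22-2f$ with the opposite discriminant form, and then apply Lemma 2.7.

\smallskip
(a) Take type (I) and $\Lambda_0=L$, which is self-dual and non-split. Take $\Lambda_1$ self-dual and non-split. Their sum is split.

\smallskip
(b) Take type (II), and let $\Lambda_0$ be the preimage of $U$ in $L^\vee$. Take $\Lambda_1=N_0(p)\oplus N_1$, where $N_0$ is non-split of rank $2\sigma_0$ and $N_1$ is split of rank $22-2f-2\sigma_0\geq0$. The spaces $V_0$ and $V_1$ both have the non-trivial unramified signed discriminant, so $\Lambda$ is split.

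\smallskip
(c) Write $U=zU_0$ with $U_0\subset\FF_q$, and put $\beta=z^{q+1}$.

Suppose that $p$ is odd. Take $\pi^2=\epsilon p$ with $\epsilon\in\cO_F^\times$, and $a\equiv\beta\epsilon$ modulo $p$. Then $(B,-pQ)=(\FF_q,\Tr\beta x^2)$. Let $\Lambda_0$ be the preimage of $U_0$. Its discriminant group is killed by $p$ and has dimension $2\sigma_0-f\leq22-2f$, so $\Lambda_1$ exists. Multiplying both $\epsilon$ and $a$ by a non-square unit keeps $B$ and changes $\det V_0$ by a non-square unit. For one of the two choices $\Lambda$ is split.

Suppose that $p=2$. Rescaling $z$, we may assume that $\beta=1$. Take $a=1$ and $\pi^2-2\epsilon\pi+2=0$, where $\epsilon\in\cO_F^\times$ and $\Tr(\epsilon^{-1})$ is odd. Then $L^\vee=\frac12L$. On $L^\vee/L\simeq\FF_2^{2f}$ the pairing takes values in $\frac12\ZZ/\ZZ$, and $B$ is Lagrangian for it. The element $\chi=(\epsilon\pi)^{-1}\in B$ has $Q(\chi)=\frac12$. For $y=(x_0+x_1\pi)/2$ with $x_i\in\cO_F$ we have
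\[ (y,y)\equiv\tfrac12\Tr(x_0)\equiv(y,\chi)\pmod{\ZZ_2}. \]
Put $U_1=U_0\oplus\langle\chi\rangle$. Then $U_1^\perp/U_1$ is symplectic. Let $Z_1\subset U_1^\perp$ be the preimage of a Lagrangian complement of $B/U_1$. The form $Q$ is additive on $Z_1$. Its kernel $Z$ has dimension $f-1$, and $Z\cap B=U_0$. Let $\Lambda_0$ be the preimage of $Z$.

The pairing on the plane $Z^\perp/Z$ is not alternating, as $\chi\notin Z$. So this plane has an orthogonal basis on which $Q$ takes values $s_1/4$ and $s_2/4$, with $s_i$ odd. Let $\Lambda_1$ be the sum of the form $-s_1y_1^2-s_2y_2^2$ and $10-f$ hyperbolic planes. The determinant of $\Lambda$ is $-1$ or $-5$ modulo squares. Replacing $s_1$ by $5s_1$ if necessary makes $\Lambda$ split.
\qed

\hd{Theorem 4.2.}
{\em Let $p$ be any prime and $X$ a K3 surface over $\bar\FF_p$. Then $X$ has a CM lift if and only if it has finite height, or it is supersingular and its period $(D,\cK)$ satisfies one of the following:
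\begin{itemize}
\item[\rm(a)] $\cK$ is defined over $\FF_{p^{2\sigma_0}}$;
\item[\rm(b)] $\cK$ is defined over $\FF_{p^{2f}}$ for some $1\leq f\leq11-\sigma_0$;
\item[\rm(c)] $(D,\cK)\simeq\sP(f,U)$, where $f\leq10$, $U$ lies in an $\FF_{p^f}$-line, and $f+2\sigma_0\leq22$ if $p$ is odd.
\end{itemize}
In the supersingular case the lift can be taken projective.}

\medskip\pf
The case of finite height is \cite{IIK}, Theorem 1.1. Let $X$ be supersingular. If it has a CM lift, then $f\leq10$ by Lemma 2.4, and Theorem 2.8 gives (a), (b) or (c) according as the type is (I), (II) or (III).

Conversely, suppose that one of the conditions holds. If $\sigma_0=1$, then (a) holds and we use it. Take $\Lambda$ as in Lemma 4.1. By \S1.2 we may twist $X$ so that it has the same period as $H(\Lambda)$. Since $\det b=1$, the space $H(\Lambda)^{\phi=1}\otimes\QQ_p$ has the determinant of $V$, which is $-1$. So $H(\Lambda)\simeq H(X)$ by Lemma 1.3, and Proposition 3.5 gives the lift.
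\qed

\hd{Corollary 4.3.}
{\em Let $p\geq5$. For every $\sigma_0$ some supersingular K3 surface of Artin invariant $\sigma_0$ has a CM lift, and for $\sigma_0=8,9,10$ it is unique. The number of supersingular K3 surfaces over $\bar\FF_p$ with a CM lift is $2p^{17}+O(p^{16})$.}

\medskip\pf
By Lemma 1.5, condition (a) holds for exactly one period for each $\sigma_0$. Condition (b) requires $\sigma_0\leq5$, and (c) with $U\neq0$ requires $\sigma_0\leq7$. This proves the first sentence.

In (c) there are two $\FF_q$-lines up to the action of $\mu_{q+1}$. Each contains $O(p^{j(f-j)-j(j+1)/2})$ totally isotropic subspaces of dimension $j$, and the exponent is at most $15$. So only (b) matters for the count.

Put $r_j=(e,\phi^je)$ for $\sigma_0\leq j<2\sigma_0$, so that $r_{\sigma_0}\neq0$. Periods are classified by the $r_j$ up to the substitutions $r_j\mapsto\lambda^{1+p^j}r_j$, and the automorphism group is the stabilizer (\cite{O1}, Theorem 3.21). Its order is at most $p^{\sigma_0}+1$. For $\sigma_0=4$ it is $2$, except for $\sP(4,0)$. Lemma 1.5 gives
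\[ m(\sigma_0,f)=p^{\,2f(\sigma_0-1)-\sigma_0(2\sigma_0-1)}\bigl(1+O(1/p)\bigr). \]
For $(\sigma_0,f)=(2,9)$, $(3,7)$, $(4,7)$, $(5,6)$ the exponents are $12$, $13$, $14$, $3$. Hence all pairs other than $(3,8)$ contribute $O(p^{16})$ periods.

For $(3,8)$ the exponent is $17$. If $r_4\neq0$, the automorphism group is $\{\pm1\}$. A period with $r_4=0$ is determined by
\[ r_5^{(p^3+1)/(p+1)}\big/\,r_3^{(p^5+1)/(p+1)}\ \in\ \FF_{p^{16}}, \]
so there are at most $p^{16}$ of these. The total is $2m(3,8)+O(p^{16})$.
\qed

\hd{Remark 4.4.}
Theorem 4.2 is a statement over $\bar\FF_p$. As in \cite{IIK}, for a surface given over a finite field we allow an extension of that field, and we do not bound its degree.

\end{document}
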